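\documentclass[11pt]{article}

\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks[2]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\su}{\mathsf u}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}

\title{Finite-time blowup for Navier--Stokes equations\\
with horizontal hyperdissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
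\maketitle

\begin{abstract}
We prove that the three-dimensional incompressible Navier--Stokes
equations with horizontal dissipation $(-\Delta_h)^\alpha$ develop
singularities in finite time, with no external force, for every
sufficiently large $\alpha$. The initial data are smooth and compactly
supported, they can be taken arbitrarily small in $H^{1/2}(\R^3)$, and
the velocity becomes unbounded in an arbitrarily short time. A Coriolis
force of any fixed strength is allowed. Thus Lions' global regularity
theorem for $\alpha\ge5/4$ has no horizontal analogue, however
subcritical the energy may be. The same conclusion holds for the
primitive equations with horizontal hyperviscosity. On a plane of
mirror symmetry, the velocity solves a two-dimensional hyperviscous
Burgers equation whose forcing is bounded by the kinetic energy. We
construct a backward self-similar solution of this Burgers equation
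from a band-limited solitary wave, which gains energy by leaving a
wake behind it. A topological argument shows that the singularity
survives the forcing. The proof uses no numerical input.
\end{abstract}

\section{Introduction}

This paper concerns singularity formation in a viscous incompressible
fluid whose dissipation is purely horizontal and of high order. Write
$x=(x_h,x_3)\in\R^2\times\R$, $u=(u_h,u_3)$, and
$\Lambda_h=(-\Delta_h)^{1/2}$. The Cauchy problem is
\begin{equation}\label{eq:NS}
 \left\{
 \begin{aligned}
 &\partial_tu+\nu\Lambda_h^{2\alpha}u-\nu_1\Delta_hu+\Omega e_3\times u
       +(u\cdot\nabla)u+\nabla p=0,
       &&x\in\R^3,\\
 &\dv u=0,\qquad u|_{t=0}=u_0,
 \end{aligned}
 \right.
\end{equation}
with $\nu>0$, $\nu_1\ge0$, and $\Omega\in\R$. Horizontal hyperviscosity,
that is, $\alpha>1$, is a common closure in models of the atmosphere and
the ocean. The terms containing $\nu_1$ and $\Omega$ are included to show
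that they do not prevent blowup, and the reader may set them to zero.

Without those two terms, the Sobolev index left invariant by the
natural dilation is $s_c=5/2-2\alpha$. For $0<\alpha\le1$, Feng, Wang
and Wu \cite{FWW} determined the spaces $H^s$, $s>0$, in which the
problem is well-posed, and obtained global solutions when the datum is
small or the rotation is fast. The fate of large solutions at a fixed
rotation rate is the main question left by this theory. Scaling
suggests an answer for $\alpha\ge5/4$, because then $s_c\le0$ and the
energy is critical or subcritical. For the isotropic operator
$(-\Delta)^\alpha$, this is exactly the range in which Lions
\cite{Lions} proved global regularity. One may therefore expect that
horizontal dissipation of sufficiently high order rules out
singularities. We show that it does not.

\begin{itemize}
\item \emph{Unforced blowup above the Lions exponent.}
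For all large $\alpha$, some smooth compactly supported data produce
solutions of \eqref{eq:NS} whose velocity becomes unbounded in finite
time. The nonlinearity and the pressure are those of the Navier--Stokes
equations. For integer $\alpha$, the dissipation is a differential
operator.
\item \emph{Blowup for the primitive equations.}
The result also holds for the hydrostatic system. With the horizontal
Laplacian alone, that system is globally regular on a periodic box
\cite{CLT}.
\item \emph{A self-similar solution of the hyperviscous Burgers equation.}
Both results come from a backward self-similar solution of the real
vector Burgers equation on $\R^2$ with dissipation $(-\Delta)^\alpha$.
We construct it by a perturbation argument at $\alpha=\infty$.
\end{itemize}

\subsection{Related work}

The well-posedness theory with horizontal viscosity goes back to Chemin
et~al.~\cite{CDGG}, Iftimie \cite{Iftimie}, and Paicu \cite{Paicu}; see
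\cite{FWW} for the fractional case and further references. On the
hyperdissipative side, Tao \cite{Tao09} weakened Lions' assumption by a
logarithm. Yang, Jiu and Wu \cite{YJW} proved global regularity at the
exponent $5/4$ when each velocity component lacks dissipation in one
direction, the missing direction being different for the three
components. In \eqref{eq:NS}, all components lack the same direction.
We know of no earlier blowup result for \eqref{eq:NS}.

Tao \cite{Tao16} proved blowup for a Navier--Stokes equation with an
averaged nonlinearity. For the true nonlinearity, C\'ordoba,
Mart\'inez-Zoroa and Zheng \cite{CMZ} obtained blowup with weak
fractional dissipation and a force. Blowup from smooth data has
recently been established for the unforced Euler equations
\cite{OpenAI,ABC,Zheng}, and for the Navier--Stokes equations with a
smooth force; for the latter see \cite{LR} and the references there.
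Our solutions are both dissipative and unforced. Their construction is
independent of these works.

The restriction of a fluid equation to an invariant line or plane was
used to prove blowup by E and Engquist \cite{EE} for the Prandtl
equation, and by Cao et~al.~\cite{CINT} and Wong \cite{Wong} for the
inviscid primitive equations. Data concentrated near $x_3=0$, with
large amplitude and small $H^{1/2}$ norm, were used in \cite{FWW} to
prove norm inflation at $\alpha=1$. We use both ideas.

For gradient fields, the hyperviscous Burgers equation is of
Kuramoto--Sivashinsky type. Blowup is known for related equations with
a superquadratic nonlinearity or with special boundary conditions; see
\cite{BBT,LT}. The convergence of hyperviscosity to a Galerkin
truncation as $\alpha\to\infty$ was emphasized by Frisch
et~al.~\cite{Frisch}, and the Hamiltonian structure of the truncated
one-dimensional equation was studied in \cite{AKM}. Our nondegeneracy
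proof follows the usual pattern for ground states, which combines
positivity with a scaling identity \cite{Weinstein,FL}; positivity on
the Fourier side was used by Albert \cite{Albert}. The cubic
cancellation in \eqref{eq:cubic} is familiar from the anisotropic KPZ
equation \cite{Wolf}. The passage from a profile to a blowup solution by
adjusting finitely many unstable directions is also standard; see, for
example, \cite{MRRS}.

\subsection{Main results}

All fields are real. A solution is called \emph{classical} on $[0,T)$
if it is continuous in time with values in $H^m$ for every $m$. Each
divergence-free $u_0\in H^\infty=\bigcap_mH^m$ has a unique maximal
classical solution. Its lifespan is denoted by $T_*$.

\begin{theorem}[Blowup for the Navier--Stokes equations]\label{thm:NS}
There is an absolute constant $\alpha_0$ with the following property.
Let $\alpha\ge\alpha_0$, $\nu>0$, $\nu_1\ge0$, and $\Omega\in\R$. For
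all $\varepsilon,T_0>0$, there is a divergence-free
$u_0\in C_c^\infty(\R^3;\R^3)$ such that the maximal classical solution
of \eqref{eq:NS} satisfies
\[
 \|u_0\|_{H^{1/2}}<\varepsilon,\qquad T_*\le T_0,\qquad
 \int_0^{T_*}\|u(t)\|_{L^\infty}^2\,dt=\infty .
\]
\end{theorem}

The primitive equations are
\begin{equation}\label{eq:PE}
 \left\{
 \begin{aligned}
 &\partial_tu_h+\nu\Lambda_h^{2\alpha}u_h-\nu_1\Delta_hu_h+\Omega u_h^\perp
       +(u\cdot\nabla)u_h+\nabla_hp=0,\\
 &\partial_3p=0,\qquad \dv u=0,
 \end{aligned}
 \right.
\end{equation}
where $u_h^\perp=(-u_2,u_1)$. We pose them on $\R^2\times\T$,
$\T=\R/2\mathbb Z$, with $u_h$ even and $u_3$ odd in $x_3$. This
describes a layer $0<x_3<1$ between impermeable walls. The unknown is
$u_h$, subject to $\int_\T\dv_hu_h\,dx_3=0$, and
$u_3=-\int_0^{x_3}\dv_hu_h$.

\begin{theorem}[Blowup for the primitive equations]\label{thm:PE}
For the same parameters as in Theorem~\ref{thm:NS}, there is a smooth
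compactly supported datum for \eqref{eq:PE} whose maximal classical
solution satisfies
\[
 \|u_h(0)\|_{H^{1/2}}<\varepsilon,\qquad T_*\le T_0,\qquad
 \int_0^{T_*}\|u_h(t)\|_{L^\infty}^2\,dt=\infty .
\]
\end{theorem}

Both theorems rest on the following two-dimensional result.

\begin{theorem}[Self-similar blowup for the Burgers equation]
\label{thm:profile}
Let $\alpha\ge\alpha_0$ and $\beta=1/(2\alpha)$. There is a nonzero
$V_*\in H^\infty(\R^2;\R^2)$ such that
\[
 v(t,x)=(T-t)^{\beta-1}V_*\bigl(x/(T-t)^\beta\bigr)
\]
solves $\partial_tv+(v\cdot\nabla)v+(-\Delta)^\alpha v=0$ on
$(-\infty,T)\times\R^2$.
\end{theorem}

\begin{remark}[The role of vertical viscosity]
The absence of vertical dissipation is essential. Suppose that
$-\nu_3\partial_3^2u$, with $\nu_3>0$, is added to \eqref{eq:NS}, and
that $\alpha\ge6$. Lemma~\ref{lem:local} and its proof remain valid.
Since
\[
 \|u\|_\infty^2\le C\bigl(\|u\|_2+\|\Lambda_h^\alpha u\|_2\bigr)
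                 \bigl(\|u\|_2+\|\partial_3u\|_2\bigr),
\]
the energy identity bounds $\int_0^T\|u\|_\infty^2\,dt$ for every finite
$T$. Hence all classical solutions are then global.
\end{remark}

\begin{remark}[Scope of the results]
We do not compute $\alpha_0$, and we prove nothing for
$\alpha<\alpha_0$. In particular, the range $0<\alpha\le1$ of
\cite{FWW} is not covered. There the Burgers equation has a maximum
principle, so our mechanism is unavailable. Moreover, the proof shows
that some member of a finite-dimensional family of data blows up no
later than a prescribed time. It does not exclude a first singularity
at an earlier time or off the plane $x_3=0$, and we make no claim about
the shape of the three-dimensional singularity.
\end{remark}

\subsection{Outline of the proof}

If $u_h$ is even and $u_3$ is odd in $x_3$, the trace
$v=u_h|_{x_3=0}$ solves the hyperviscous Burgers equation on $\R^2$,
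forced by the pressure and by lower-order terms. The energy of $u$ does
not control $v$. It does control the pressure gradient on the plane, in
$H^{-4}(\R^2)$. For large $\alpha$, such a force is negligible near a
self-similar singularity. We therefore need no information about the
flow off the plane.

For every constant $\epsilon$, the Burgers equation has solutions of
the form $v=(\partial_1\phi,\epsilon\partial_2\phi)$, where
\[
 \partial_t\phi+\tfrac12(\partial_1\phi)^2
   +\tfrac\epsilon2(\partial_2\phi)^2+(-\Delta)^\alpha\phi=0 .
\]
As $\alpha\to\infty$, the dissipation turns into the Fourier projection
$P$ onto the unit disk. For $\epsilon=0$, the truncated equation
conserves $\|\partial_1\phi\|_2$ and has a localized solitary wave,
given by a solution of $U=P(U^2)$. For small $\epsilon>0$, the
nonlinearity conserves only
$\|\partial_1\phi\|_2^2-\epsilon\|\partial_2\phi\|_2^2$. The moving wave
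leaves behind it a long wake that carries $\partial_2\phi$. As the wake
lengthens, the wave has to grow. We choose $\epsilon$ so that this
growth matches the self-similar rate. Treating the wave and the wake as
separate unknowns makes this a regular perturbation problem.

The linearization about the resulting profile has finitely many
unstable directions. Brouwer's theorem selects a datum for which these
directions stay under control in the presence of the pressure.

Section~\ref{sec:prelim} contains the local theory and the reduction to
the plane. The solitary wave is constructed in Section~\ref{sec:wave}.
Theorem~\ref{thm:profile} is proved in Section~\ref{sec:profile}, and
Theorems~\ref{thm:NS} and~\ref{thm:PE} in Section~\ref{sec:blowup}.

\section{Preliminaries and reduction to a plane}\label{sec:prelim}

Replacing $u$ by $\nu^{-1}u(t/\nu,x)$ changes only the values of
$\nu_1$, $\Omega$, $\varepsilon$, and $T_0$. We assume from now on that
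\[
 \nu=1,\qquad \alpha\ge6,\qquad \beta=\frac1{2\alpha}\le\frac1{12}.
\]
On $\R^2$ we write $\Lambda=(-\Delta)^{1/2}$ and
$\widehat f(\xi)=(2\pi)^{-2}\int f(y)e^{-iy\cdot\xi}\,dy$, so that
$\widehat{fg}=\widehat f*\widehat g$. The partial transform in $x_h$ is
denoted by $\mathcal F_h$. To treat the two systems together, put
\[
 \su=u\quad\text{for \eqref{eq:NS}},\qquad
 \su=u_h\quad\text{for \eqref{eq:PE}}.
\]

\subsection{Classical solutions}

\begin{lemma}\label{lem:local}
For either system, every datum in $H^\infty$ satisfying the constraints
has a unique maximal classical solution, and
$\|\su(t)\|_2\le\|\su(0)\|_2$. If $T_*<\infty$, then
$\int_0^{T_*}\|\su\|_\infty^2\,dt=\infty$. On a common compact interval
of existence, the map from data in $H^3$ to solutions in $C_tH^3$ is
continuous.
\end{lemma}

\begin{proof}
The pressure and the Coriolis term do not contribute to any Sobolev
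energy, and the term containing $\nu_1$ has a favorable sign. This gives
the $L^2$ bound. Since $\partial_3u_3=-\dv_hu_h$, each first derivative
of $u_3$ is a combination of components of $\nabla_hu$. Hence, for
$|\gamma|\le m$, the commutator $[\partial^\gamma,u\cdot\nabla]\su$ is a
sum of products $(\partial^a\nabla_hu)(\partial^b\su)$ with
$|a|+|b|\le m$. The Gagliardo--Nirenberg inequality bounds these
products in $L^2$ by
\[
 C_m\bigl(\|\nabla_hu\|_\infty\|\su\|_{H^m}
           +\|\su\|_\infty\|\nabla_hu\|_{H^m}\bigr).
\]
For both systems,
$\|u\|_{H^m}+\|\nabla_hu\|_{H^m}
\le C(\|\su\|_{H^m}+\|\Lambda_h^\alpha\su\|_{H^m})$. Young's inequality
gives
\begin{equation}\label{eq:Hm}
 \frac{d}{dt}\|\su\|_{H^m}^2
 \le C_m\bigl(1+\|\nabla_hu\|_\infty+\|\su\|_\infty^2\bigr)\|\su\|_{H^m}^2 .
\end{equation}
The norms in the coefficient are bounded by $C\|\su\|_{H^4}$. Friedrichs
approximation therefore yields a local classical solution, which
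continues as long as the coefficient is integrable in time. For the
difference $w=\su'-\su$ of two solutions, the usual $H^3$ estimate gives
\[
 \frac{d}{dt}\|w\|_{H^3}^2
 \le C\bigl(1+\|\su\|_{H^4}^2+\|w\|_{H^3}^2\bigr)\|w\|_{H^3}^2 .
\]
In \eqref{eq:PE}, the extra horizontal derivative in $u_3'-u_3$ is
absorbed by the dissipation. Uniqueness and continuity follow.

Suppose that $T_*<\infty$ and $\int_0^{T_*}\|\su\|_\infty^2\,dt<\infty$.
Horizontal integration by parts gives
\begin{align*}
 \frac12\frac{d}{dt}\|\partial_3\su\|_2^2
   +\|\Lambda_h^\alpha\partial_3\su\|_2^2
 &\le-\int\bigl(\partial_3u_h\cdot\nabla_h\su
       -(\dv_hu_h)\,\partial_3\su\bigr)\cdot\partial_3\su\,dx\\
 &\le C\|\su\|_\infty\|\partial_3\su\|_2\|\nabla_h\partial_3\su\|_2 .
\end{align*}
By Gronwall's inequality and the energy identity,
$(1+\Lambda_h^\alpha)(\su,\partial_3\su)\in L^2(0,T_*;L^2)$. Since
$\alpha>3$, the spatial norm of this field bounds $\nabla_h\su$ and
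$\nabla_h^2\su$ in $L^\infty$, and hence bounds
$\|\nabla_hu\|_\infty$. The coefficient in \eqref{eq:Hm} is thus
integrable up to $T_*$, which contradicts maximality.
\end{proof}

By uniqueness, \eqref{eq:NS} preserves the class of fields with $u_h$
even and $u_3$ odd in $x_3$. We call such solutions \emph{symmetric}.
Solutions of \eqref{eq:PE} are symmetric by definition.

\subsection{The equation for the trace}

\begin{lemma}\label{lem:trace}
Let $u$ be a symmetric classical solution of \eqref{eq:NS} or
\eqref{eq:PE}. Then $v=u_h|_{x_3=0}$ solves
\begin{equation}\label{eq:burgers}
 \partial_tv+\Lambda^{2\alpha}v+v\cdot\nabla v
   =F-\Omega v^\perp+\nu_1\Delta v\qquad\text{on }\R^2,
\end{equation}
where $F=-\nabla_hp|_{x_3=0}$ satisfies, with an absolute constant $C$,
\begin{equation}\label{eq:pressure}
 \|F(t)\|_{H^{-4}(\R^2)}\le C\bigl(\|\su(0)\|_2^2+|\Omega|\|\su(0)\|_2\bigr).
\end{equation}
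\end{lemma}

\begin{proof}
Equation \eqref{eq:burgers} holds because $u_3=0$ on the plane. For
\eqref{eq:NS}, write $p=-u_3^2+p_1+p_2$, where
\[
 -\Delta p_1=\dv_h\dv_h(u_h\otimes u_h)+2\partial_3\dv_h(u_3u_h)
              -\Delta_h(u_3^2),\qquad
 -\Delta p_2=\Omega\dv_hu_h^\perp .
\]
The term $u_3^2$ does not contribute to $F$. With $k=|\xi_h|$, the Green
function of $k^2-\partial_3^2$ is $e^{-k|x_3|}/(2k)$, and its derivative
is bounded by $1/2$. Therefore
\begin{align*}
 |\mathcal F_h\nabla_hp_1(\xi_h,0)|
  &\le Ck^2\int_\R|\mathcal F_h(u\otimes u)(\xi_h,x_3)|\,dx_3
   \le Ck^2\|u\|_2^2,\\
 |\mathcal F_h\nabla_hp_2(\xi_h,0)|
  &\le C|\Omega|k^{1/2}\|\mathcal F_hu(\xi_h,\cdot)\|_{L^2(\R)} .
\end{align*}
Since $\int_{\R^2}k^4(1+k^2)^{-4}\,d\xi_h<\infty$, these bounds and
Lemma~\ref{lem:local} give \eqref{eq:pressure}.

For \eqref{eq:PE}, average the equation over $x_3\in\T$, and denote the
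average by a bar. Then $F$ is the projection of
$\dv_h\overline{u_h\otimes u_h}+\Omega\overline{u}_h^{\,\perp}$ onto
gradient fields. The embedding $L^1(\R^2)\subset H^{-3}(\R^2)$ gives
\eqref{eq:pressure}.
\end{proof}

\subsection{Similarity variables}

For $0<T\le1$, set
\begin{equation}\label{eq:similarity}
 \tau=T-t=Te^{-s},\qquad y=x/\tau^\beta,\qquad
 v(t,x)=\tau^{\beta-1}V(s,y).
\end{equation}
Then \eqref{eq:burgers} becomes
\begin{equation}\label{eq:V}
 \partial_sV+\cL V+V\cdot\nabla V=f,\qquad
 \cL=1-\beta+\beta y\cdot\nabla+\Lambda^{2\alpha},
\end{equation}
with $f=\tau^{2-\beta}F(t,\tau^\beta\cdot)-\Omega\tau V^\perp
+\nu_1\tau^{1-2\beta}\Delta V$. A change of variables gives
$\|F(\tau^\beta\cdot)\|_{H^{-4}}\le\tau^{-5\beta}\|F\|_{H^{-4}}$. Since
$\beta\le1/12$,
\begin{equation}\label{eq:f}
 \|f\|_{H^{-4}}\le C\tau^{5/6}\bigl(\|F\|_{H^{-4}}+|\Omega|+\nu_1\bigr)
        \bigl(1+\|V\|_{H^1}\bigr).
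\end{equation}
In these variables, the semigroup $e^{-t\Lambda^{2\alpha}}$ takes the
form
\begin{equation}\label{eq:semigroup}
 \widehat{e^{-s\cL}g}(\xi)
 =e^{-(1-3\beta)s}e^{-|\xi|^{2\alpha}(e^s-1)}\,\widehat g(e^{\beta s}\xi).
\end{equation}
We always understand \eqref{eq:V} through Duhamel's formula for
\eqref{eq:semigroup}. The substitution $\eta=e^{\beta s}\xi$ shows that,
for $b\ge\max(a,0)$,
\begin{equation}\label{eq:smoothing}
 \|e^{-s\cL}\|_{H^b\to H^b}\le e^{-5s/6},\qquad
 \|e^{-s\cL}\|_{H^a\to H^b}\le C\bigl(1+s^{-(b-a)\beta}\bigr)e^{-5s/6}.
\end{equation}
We also use the bound
\begin{equation}\label{eq:bilinear}
 \|V\cdot\nabla V'\|_{H^{-4}}\le C\|V\cdot\nabla V'\|_1
   \le C\|V\|_{H^1}\|V'\|_{H^1}.
\end{equation}

A \emph{profile} is a field $V_*\in H^2(\R^2;\R^2)$ such that
\begin{equation}\label{eq:profile}
 V_*=-\int_0^\infty e^{-s\cL}(V_*\cdot\nabla V_*)\,ds .
\end{equation}
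A profile is a stationary solution of \eqref{eq:V} with $f=0$. If it
belongs to $H^m$, $m\ge2$, then $V_*\cdot\nabla V_*\in H^{m-1}$, and
\eqref{eq:smoothing} gives $V_*\in H^{m+1}$. Thus every profile lies in
$H^\infty$, and Theorem~\ref{thm:profile} amounts to the existence of a
nonzero profile.

\section{A band-limited solitary wave}\label{sec:wave}

Let $D$ be the open unit disk in $\R^2$, and let $P$ be the Fourier
multiplier with symbol $\one_D$. For a radial function $H$, we write
$H(r)$ for its value on the circle of radius $r$.

\begin{proposition}\label{prop:wave}
There is a bounded radial function $h$, positive on $D$, such that
\begin{equation}\label{eq:h}
 h=\one_D\,(h*h).
\end{equation}
Every $f\in L^2(\R^2;\mathbb C)$ satisfying
\begin{equation}\label{eq:kernel}
 f=2\,\one_D\,(h*f)
\end{equation}
is a linear combination of $\xi_1h$ and $\xi_2h$.
\end{proposition}

\begin{proof}
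\emph{Existence.}
Maximize $J(f)=\int f\,(f*f)$ over real even $f\in L^2(D)$ with
$\|f\|_2\le1$. By Young's inequality, $J$ is continuous on $L^{3/2}$. By
the Riesz rearrangement inequality \cite[Theorem~3.7]{LL}, a maximizing
sequence may be taken nonnegative, radial, and nonincreasing. By Helly's
theorem, a subsequence converges almost everywhere. Being bounded in
$L^2(D)$, it converges in $L^{3/2}(D)$. Its limit $f$ is a maximizer,
with $J(f)>0$ and $\|f\|_2=1$. The Euler--Lagrange equation is
$f*f=J(f)f$ on $D$, so $h=f/J(f)$ solves \eqref{eq:h}.

The function $H=h*h$ is bounded and continuous. Hence $h$ is bounded.
Being radial and nonincreasing, $h$ has bounded variation, and so $H$ is
Lipschitz. If the support of $h$ has radius $r\le1$, then $H>0$ on the
open disk of radius $2r$. By \eqref{eq:h}, $r=1$ and $H(1)>0$. Write
$h=H(1)\one_D+h_1$, where $h_1\ge0$ is radial and nonincreasing. The
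convolution of two such functions is again radial and nonincreasing,
and $\one_D*\one_D$ is strictly decreasing for $|\xi|<2$. Therefore $h$
is strictly decreasing on $D$.

\smallskip
\noindent\emph{Odd solutions of \eqref{eq:kernel}.}
It suffices to consider real solutions. Fix a unit vector $e$, let
$\xi^*$ be the reflection of $\xi$ across $e^\perp$, and put
$D_e=\{\xi\in D:\xi\cdot e>0\}$. For a function that is odd under this
reflection, \eqref{eq:kernel} reads
\[
 f(\xi)=2\int_{D_e}k(\xi,\eta)f(\eta)\,d\eta\quad(\xi\in D_e),\qquad
 k(\xi,\eta)=h(\xi-\eta)-h(\xi-\eta^*).
\]
The kernel $k$ is symmetric and nonnegative, and it is positive when
$|\xi-\eta|<1$. Multiplying \eqref{eq:h} by $\xi\cdot e$ shows that
$\psi=(\xi\cdot e)h$ is a solution, and $\psi>0$ on $D_e$. If $f$ is any
odd solution, expanding the square gives
\[
 \iint_{D_e\times D_e}k(\xi,\eta)\psi(\xi)\psi(\eta)
 \left(\frac{f(\xi)}{\psi(\xi)}-\frac{f(\eta)}{\psi(\eta)}\right)^2d\xi\,d\eta
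 =\int_{D_e}f^2-\int_{D_e}f^2=0 .
\]
Since $D_e$ is connected, $f$ is a multiple of $(\xi\cdot e)h$.

Now let $f$ be any solution orthogonal to $\xi_1h$ and $\xi_2h$. For
each $e$, the odd part of $f$ is a solution orthogonal to
$(\xi\cdot e)h$, and hence vanishes. Thus $f$ is radial. It remains to
prove that $f=0$.

\smallskip
\noindent\emph{Radial solutions.}
Put $G=2h*f$, so that $f=\one_DG$. As above, $f$ is bounded and $G$ is
Lipschitz. The operator $\mathcal S=\xi\cdot\nabla+2$ satisfies
$\mathcal S(a*b)=\mathcal Sa*b+a*\mathcal Sb$. If $\varsigma$ denotes
arc length on $\partial D$, then
\[
 \mathcal SH=2h*\mathcal Sh,\qquad
 \mathcal Sh=\one_D\,\mathcal SH-H(1)\varsigma .
\]
Pair the first identity with $f$ and insert the second. Since $h$ is
even,
\[
 \int_DG\,\mathcal SH=\int f\,\mathcal SH=\int G\,d(\mathcal Sh)
 =\int_DG\,\mathcal SH-2\pi H(1)G(1).
\]
Hence $G(1)=0$. Consequently $f$ is Lipschitz on all of $\R^2$, and
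\[
 \partial_1f=\one_D\,\partial_1G=2\,\one_D\,(h*\partial_1f).
\]
The function $\partial_1f$ is odd in $\xi_1$, so it equals $c\,\xi_1h$
for some $c$. Thus $f(r)=-c\int_r^1\rho\,h(\rho)\,d\rho$. On the other
hand, $f$ and $h$ are eigenfunctions of the self-adjoint operator
$g\mapsto\one_D(h*g)$ on $L^2(D)$, with eigenvalues $1/2$ and $1$.
Therefore $\int fh=0$, which forces $c=0$.
\end{proof}

Define $U$ by $\widehat U=h$. Then $U\in H^\infty(\R^2)$ is real and
radial, and
\begin{equation}\label{eq:U}
 U=P(U^2).
\end{equation}
The operator $z\mapsto P(Uz)$ is Hilbert--Schmidt on $L^2$. By
Proposition~\ref{prop:wave}, the real solutions of $z=2P(Uz)$ that are
even in $y_2$ are the multiples of $\partial_1U$. We fix
\[
 g=\partial_1(U^2)\in L^1(\R^2),\qquad\text{so that}\qquad Pg=\partial_1U .
\]

\section{Construction of the self-similar profile}\label{sec:profile}

\subsection{A system for the wave and its wake}

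For $0<\delta\le1$ and $N\in L^1(\R^2)$, define $\cR_{\delta,\beta}N$ by
\begin{equation}\label{eq:R}
 \widehat{\cR_{\delta,\beta}N}(\xi)
 =\frac1\delta\int_0^\infty
 \exp\!\left(-(1-4\beta)s-|\xi|^{2\alpha}(e^s-1)
   +i\xi_1\frac{e^{\beta s}-1}{\beta\delta}\right)
 \widehat N(e^{\beta s}\xi)\,ds
\end{equation}
when $0<\beta\le1/12$, and by
\[
 \widehat{\cR_{\delta,0}N}(\xi)=\frac{\one_D(\xi)}{\delta-i\xi_1}\,\widehat N(\xi)
\]
when $\beta=0$. Since $e^s-1\ge s$, we have
\begin{equation}\label{eq:Rbound}
 |\widehat{\cR_{\delta,\beta}N}(\xi)|
 \le\frac{C\|N\|_1}{\delta\,(1+|\xi|^{2\alpha})}
 \le\frac{C'\|N\|_1}{\delta\,(1+|\xi|)^{12}},
\end{equation}
with absolute constants. The last bound also holds for $\beta=0$.

\begin{lemma}\label{lem:scalar}
Let $\beta>0$ and $\epsilon\in\R$. Suppose that a real function
$\Psi\in H^1$, with $\partial_1\Psi\ne0$, solves
\begin{equation}\label{eq:Psi}
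 \Psi=-\cR_{\delta,\beta}\bigl((\partial_1\Psi)^2+\epsilon(\partial_2\Psi)^2\bigr).
\end{equation}
Then there is a nonzero profile.
\end{lemma}

\begin{proof}
By \eqref{eq:Rbound}, $\Psi\in H^{10}$. Put
\[
 \Phi(y)=\frac2\delta\,\Psi\Bigl(y_1+\frac1{\beta\delta},\,y_2\Bigr),\qquad
 Q=\tfrac12(\partial_1\Phi)^2+\tfrac\epsilon2(\partial_2\Phi)^2 .
\]
The translation multiplies Fourier transforms by
$e^{i\xi_1/(\beta\delta)}$. Comparing \eqref{eq:R} with
\eqref{eq:semigroup}, we see that \eqref{eq:Psi} is the identity
$\Phi=-\int_0^\infty e^{\beta s}e^{-s\cL}Q\,ds$. Moreover,
$\partial_je^{\beta s}e^{-s\cL}=e^{-s\cL}\partial_j$. The field
$V_*=(\partial_1\Phi,\epsilon\partial_2\Phi)$ satisfies
$V_*\cdot\nabla V_*=(\partial_1Q,\epsilon\partial_2Q)$, and therefore
solves \eqref{eq:profile}.
\end{proof}

The parameter $1/\delta$ is the speed of the wave in similarity
variables, and it is also the length of the wake. We take
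$\epsilon=\lambda\delta$ and measure $\partial_2\Psi$ on the scale of
the wake. Let $(\sigma_\delta w)(y)=w(\delta y_1,y_2)$. For
$n_1,n_2\in L^1$, define
\[
 \cT_{\delta,\beta}(n_1,n_2)
   =\bigl(\partial_1\Psi,\ \sigma_\delta^{-1}\partial_2\Psi\bigr),
 \qquad
 \Psi=-\cR_{\delta,\beta}\bigl(n_1+\delta\sigma_\delta n_2\bigr).
\]
The Fourier transforms of the two components of
$\cT_{\delta,0}(n_1,n_2)$ are
\begin{equation}\label{eq:Tdelta}
 \begin{aligned}
 &\frac{-i\xi_1}{\delta-i\xi_1}\,\one_D(\xi)
   \bigl[\widehat n_1(\xi)+\widehat n_2(\xi_1/\delta,\xi_2)\bigr],\\
 &\frac{-i\xi_2}{1-i\xi_1}\,\one_D(\delta\xi_1,\xi_2)
   \bigl[\widehat n_1(\delta\xi_1,\xi_2)+\widehat n_2(\xi)\bigr].
 \end{aligned}
\end{equation}
Accordingly, we define $\cT_{0,0}(n_1,n_2)$ by the Fourier transforms
\begin{equation}\label{eq:Tzero}
 \one_D(\xi)\,\widehat n_1(\xi),\qquad
 \frac{-i\xi_2}{1-i\xi_1}\,\one_{\{|\xi_2|<1\}}
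   \bigl[\widehat n_1(0,\xi_2)+\widehat n_2(\xi)\bigr].
\end{equation}

Let $\mathcal X$ be the real Hilbert space of triples
$(q,w,\mu)\in L^2\times L^2\times\R$ with $q$ even and $w$ odd in $y_2$.
For $\lambda\ge0$, consider the quadratic map of $\mathcal X$ into itself
given by
\begin{equation}\label{eq:G}
 \cG_{\delta,\beta}(\lambda;q,w,\mu)
 =\Bigl((q,w)-\cT_{\delta,\beta}\bigl(q^2+\mu g,\ \lambda w^2\bigr),\
        \langle q,\partial_1U\rangle_{L^2}\Bigr).
\end{equation}
For $\delta>0$, a zero of \eqref{eq:G} gives a function $\Psi$ such that
\begin{equation}\label{eq:Psimu}
 q=\partial_1\Psi,\qquad \sigma_\delta w=\partial_2\Psi,\qquad
 \Psi=-\cR_{\delta,\beta}\bigl((\partial_1\Psi)^2
        +\lambda\delta(\partial_2\Psi)^2+\mu g\bigr).
\end{equation}
The last component of \eqref{eq:G} fixes the position of the wave. The
auxiliary unknown $\mu$ will be made to vanish by the choice of
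$\lambda$.

\subsection{Two convergence lemmas}

Call a bounded set $\mathcal N\subset L^1(\R^2)$ \emph{tight} if
$\sup_{n\in\mathcal N}\int_{|y|>R}|n|\to0$ as $R\to\infty$. The Fourier
transforms of its elements are uniformly bounded and equicontinuous. If
$\mathcal C\subset L^2$ is compact, then
$\{\varphi z:\varphi\in\mathcal C,\ \|z\|_2\le1\}$ is tight.

\begin{lemma}\label{lem:T}
Regard $\cT_{\delta,\beta}$ as an operator from $L^1\times L^1$ to
$L^2\times L^2$.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item The operators $\cT_{\delta,0}$, $0\le\delta\le1$, are uniformly
bounded. As $\delta\to0$, $\cT_{\delta,0}(n_1,n_2)\to\cT_{0,0}(n_1,n_2)$,
uniformly for $n_1$ in a tight set and $n_2$ in a bounded subset of
$L^1\cap L^2$.
\item For fixed $\delta>0$, the operators $\cT_{\delta,\beta}$,
$0\le\beta\le1/12$, are uniformly bounded. As $\beta\to0$,
$\cT_{\delta,\beta}(n_1,n_2)\to\cT_{\delta,0}(n_1,n_2)$, uniformly for
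$n_1,n_2$ in a tight set.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The two expressions in \eqref{eq:Tdelta}, and those in
\eqref{eq:Tzero}, are bounded by $C(\|n_1\|_1+\|n_2\|_1)$ times the
square-integrable functions $\one_D$ and
$\one_{\{|\xi_2|<1\}}(1+\xi_1^2)^{-1/2}$, respectively. In the first
expression, the multiplier tends to $\one_D$ in $L^2$, and the term
containing $n_2$ has $L^2$ norm at most $C\delta^{1/2}\|n_2\|_2$. The
second expression converges at each $\xi$ with $|\xi_2|<1$, uniformly in
$(n_1,n_2)$, by equicontinuity. Dominated convergence completes the
proof.

(ii) Boundedness follows from \eqref{eq:Rbound}. The function
$N=n_1+\delta\sigma_\delta n_2$ ranges over a tight set. If $|\xi|>1$,
the first bound in \eqref{eq:Rbound} tends to zero. If $|\xi|<1$, the
integrand in \eqref{eq:R} is bounded by $Ce^{-2s/3}$, and tends to
$e^{-(1-i\xi_1/\delta)s}\widehat N(\xi)$ uniformly in $N$. Thus
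$\widehat{\cR_{\delta,\beta}N}(\xi)\to\widehat{\cR_{\delta,0}N}(\xi)$
for $|\xi|\ne1$, uniformly in $N$. By \eqref{eq:Rbound} and dominated
convergence, $\cR_{\delta,\beta}N\to\cR_{\delta,0}N$ in $H^1$, again
uniformly.
\end{proof}

A zero of a differentiable map is \emph{nondegenerate} if the derivative
there is invertible. We use the following form of the implicit function
theorem.

\begin{lemma}\label{lem:IFT}
Let $I$ be a compact interval. For small $\eta\ge0$, let
$\cG_\eta(\lambda;\cdot):\mathcal X\to\mathcal X$ be polynomial maps of
degree two, whose coefficients are continuous in $\lambda\in I$ and whose
second derivatives are bounded uniformly in $\eta$ and $\lambda$. Let
$z_0:I\to\mathcal X$ be a continuous curve of nondegenerate zeros of
$\cG_0$. Assume that, as $\eta\to0$,
\[
 \cG_\eta(\lambda;z_0(\lambda))\to0,\qquad
 D\cG_\eta(\lambda;z_0(\lambda))\to D\cG_0(\lambda;z_0(\lambda))
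\]
in norm, uniformly on $I$. Then, for all small $\eta$, $\cG_\eta$ has a
continuous curve $z_\eta$ of nondegenerate zeros, and $z_\eta\to z_0$
uniformly on $I$.
\end{lemma}

\begin{proof}
The inverses of $A_\lambda=D\cG_0(\lambda;z_0(\lambda))$ are continuous
and bounded on $I$. For small $\eta$, the map
$z\mapsto z-A_\lambda^{-1}\cG_\eta(\lambda;z)$ has derivative of norm at
most $1/2$ on a ball of fixed radius about $z_0(\lambda)$. It moves the
center of that ball by $o(1)$. The contraction principle gives a fixed
point that is continuous in $\lambda$, and the bound on the derivative
gives nondegeneracy.
\end{proof}

\subsection{The limiting system}

Let $\Pi$ be the multiplier in $y_2$ with symbol $\one_{\{|\xi_2|<1\}}$,
and set
\[
 m(y_2)=\Pi\int_\R U(y_1,y_2)^2\,dy_1 .
\]
The Fourier transform of $m$ is a positive multiple of $h(0,\xi_2)$.
Hence $m$ is even and $m'\ne0$. Put
\[
 \lambda_1=\frac{4\|U\|_2^2}{\|m'\|_2^2},\qquad I=[0,\lambda_1].
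\]

\begin{lemma}\label{lem:limit}
The map $\cG_{0,0}$ has a continuous curve of nondegenerate zeros
$(U,w_\lambda,0)$, $\lambda\in I$. The functions $w_\lambda$ are bounded
in $L^\infty$, uniformly on $I$, and
\begin{equation}\label{eq:wake-energy}
 \|w_\lambda\|_2^2=\tfrac12\|m'\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:Tzero}, the equations for $(q,\mu)$ are
$q=P(q^2+\mu g)$ and $\langle q,\partial_1U\rangle=0$. They hold for
$(q,\mu)=(U,0)$. The remaining equation is then
\begin{equation}\label{eq:wake}
 (1-\partial_1)w+\lambda\partial_2\Pi(w^2)=-\delta_0(y_1)\,m'(y_2),
\end{equation}
where $\delta_0$ is the Dirac mass. Consider the ordinary differential
equation
\[
 \frac{dW}{d\theta}+W+\lambda\partial_2\Pi(W^2)=0,\qquad W(0)=-m',
\]
in the space of odd functions in $\Pi L^2(\R)$. Bernstein's inequality
gives $\|W\|_\infty\le C\|W\|_2$, so the nonlinearity is locally
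Lipschitz. It is orthogonal to $W$. The solution is therefore global,
continuous in $\lambda$, and satisfies
\[
 \|W(\theta)\|_2=e^{-\theta}\|m'\|_2,\qquad
 \|W(\theta)\|_\infty\le Ce^{-\theta}.
\]
Set $w_\lambda(y_1,\cdot)=W(-y_1)$ for $y_1<0$ and $w_\lambda=0$ for
$y_1>0$. This function solves \eqref{eq:wake}, satisfies
\eqref{eq:wake-energy}, and is continuous in $\lambda$ with values in
$L^2$.

The derivative of $\cG_{0,0}$ is block triangular, because the equations
for $(q,\mu)$ do not contain $w$. Its first diagonal block is
\[
 (z,\mu)\longmapsto
 \bigl(z-2P(Uz)-\mu\partial_1U,\ \langle z,\partial_1U\rangle\bigr),
\]
a compact perturbation of the identity. Suppose that it annihilates
$(z,\mu)$. Then $z=Pz$. Pairing the first component with
$\partial_1U=2P(U\partial_1U)$ gives $\mu=0$. By
Proposition~\ref{prop:wave}, $z$ is a multiple of $\partial_1U$, and the
second component gives $z=0$. This block is thus invertible.

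The second diagonal block is $\mathrm{Id}+K$, where
$Kz=2\lambda(1-\partial_1)^{-1}\partial_2\Pi(w_\lambda z)$. The function
$Kz$ vanishes for $y_1>0$. For $\theta>0$,
\[
 \|Kz(-\theta,\cdot)\|_2
 \le C\int_0^\theta e^{-(\theta-\theta')}e^{-\theta'}
        \|z(-\theta',\cdot)\|_2\,d\theta'
 =Ce^{-\theta}\int_0^\theta\|z(-\theta',\cdot)\|_2\,d\theta' .
\]
In particular, $\|Kz(-\theta,\cdot)\|_2\le Ce^{-\theta/2}\|z\|_2$.
Iteration produces $n$ ordered integrals of the integrable weight
$e^{-\theta/2}$, so $\|K^{n+1}\|\le C^{n+1}/n!$. The Neumann series for
$(\mathrm{Id}+K)^{-1}$ converges.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:profile}}

\paragraph{The band-limited problem.}
Apply Lemma~\ref{lem:IFT} to $\cG_{\delta,0}$, with $\eta=\delta$. Along
the curve of Lemma~\ref{lem:limit}, the arguments of $\cT_{\delta,0}$ in
the map and in its derivative are
\[
 (U^2,\ \lambda w_\lambda^2),\qquad
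 (2U\dot q+\dot\mu g,\ 2\lambda w_\lambda\dot w),
\]
where $(\dot q,\dot w,\dot\mu)$ ranges over the unit ball of
$\mathcal X$. The first entries form a tight set. The second entries are
bounded in $L^1\cap L^2$. Lemma~\ref{lem:T}(i) therefore verifies the
hypotheses. For all small $\delta>0$, we obtain a continuous curve
$(q,w,\mu)(\lambda)$ of nondegenerate zeros of $\cG_{\delta,0}$. It
converges to $(U,w_\lambda,0)$ as $\delta\to0$, uniformly on $I$.

\paragraph{The sign of the multiplier.}
Let $\Psi$ be given by \eqref{eq:Psimu}, and write
$\epsilon=\lambda\delta$. Then $\Psi=P\Psi\in H^\infty$ and
\begin{equation}\label{eq:band}
 (\delta-\partial_1)\Psi
 +P\bigl((\partial_1\Psi)^2+\epsilon(\partial_2\Psi)^2\bigr)
 +\mu\,\partial_1U=0 .
\end{equation}
Both $\int(\partial_2\Psi)^2\partial_1^2\Psi$ and
$\int(\partial_1\Psi)^2\partial_2^2\Psi$ are equal to
$-2\int\partial_1\Psi\,\partial_2\Psi\,\partial_1\partial_2\Psi$. Also
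$\int(\partial_j\Psi)^2\partial_j^2\Psi=0$ for $j=1,2$. Hence
\begin{equation}\label{eq:cubic}
 \int\bigl((\partial_1\Psi)^2+\epsilon(\partial_2\Psi)^2\bigr)
     \bigl(\partial_1^2\Psi-\epsilon\partial_2^2\Psi\bigr)\,dy=0 .
\end{equation}
Pair \eqref{eq:band} with $\partial_1^2\Psi-\epsilon\partial_2^2\Psi$.
The term $\partial_1\Psi$ contributes nothing, and
$\|\partial_2\Psi\|_2^2=\delta^{-1}\|w\|_2^2$. We obtain
\begin{equation}\label{eq:mu}
 \mu\Bigl(-\langle\partial_1^2U,q\rangle
   +\epsilon\langle\partial_1\partial_2U,\partial_2\Psi\rangle\Bigr)
 =\delta\bigl(\|q\|_2^2-\lambda\|w\|_2^2\bigr).
\end{equation}
As $\delta\to0$, the factor multiplying $\mu$ tends to
$\|\partial_1U\|_2^2>0$, since its second term is $O(\delta^{1/2})$. By
\eqref{eq:wake-energy}, the bracket on the right tends to $\|U\|_2^2$
when $\lambda=0$, and to $-\|U\|_2^2$ when $\lambda=\lambda_1$. We can
therefore fix $\delta>0$ so small that
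\begin{equation}\label{eq:signs}
 \mu(0)>0>\mu(\lambda_1),\qquad
 \sup_{\lambda\in I}\|q(\lambda)-U\|_2<\tfrac12\|U\|_2 .
\end{equation}

\paragraph{Dissipation of finite order.}
With this $\delta$ fixed, apply Lemma~\ref{lem:IFT} to
$\cG_{\delta,\beta}$, with $\eta=\beta$, along the curve just
constructed. That curve is compact in $\mathcal X$. The arguments of
$\cT_{\delta,\beta}$ in the map and in its derivative therefore form
tight sets, and Lemma~\ref{lem:T}(ii) verifies the hypotheses. There is
thus $\beta_0\in(0,1/12]$ such that, for $0<\beta\le\beta_0$, the map
$\cG_{\delta,\beta}$ has a continuous curve of zeros that still
satisfies the strict inequalities \eqref{eq:signs}.

By the intermediate value theorem, $\mu(\lambda)=0$ for some
$\lambda\in I$. For this $\lambda$, equation \eqref{eq:Psimu} is
\eqref{eq:Psi} with $\epsilon=\lambda\delta$, and
$\partial_1\Psi=q\ne0$. Lemma~\ref{lem:scalar} gives a nonzero profile.
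This proves Theorem~\ref{thm:profile} with $\alpha_0=1/(2\beta_0)$.
\qed

\section{Blowup in three dimensions}\label{sec:blowup}

Fix $\alpha\ge\alpha_0$ and a nonzero profile $V_*$. In this section,
$X=H^1(\R^2;\R^2)$, $Y=H^{-4}(\R^2;\R^2)$, and $\|\cdot\|$ is the norm of
$X$.

\subsection{Persistence of the singularity under forcing}

In the next proposition, the forces may depend on the parameter in any
way. Only their size and the continuity of the solutions are used.

\begin{proposition}\label{prop:persistence}
There are $\kappa>0$, a compact ball $A$ in a finite-dimensional space,
and an affine map $a\mapsto V_a^0$ from $A$ into $C_c^\infty(\R^2;\R^2)$
with the following property. Let $0<T\le1$. For each $a\in A$, let
$v_a\in C([0,T);X)$ be a mild solution of \eqref{eq:burgers}, with force
$F_a\in C([0,T);Y)$ and datum
\begin{equation}\label{eq:data2D}
 v_a(0,x)=T^{\beta-1}V_a^0(x/T^\beta).
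\end{equation}
Assume that $a\mapsto v_a(t)\in X$ is continuous for each $t<T$, and that
\begin{equation}\label{eq:small}
 T^{5/6}\Bigl(|\Omega|+\nu_1+\sup_{a\in A,\ t<T}\|F_a(t)\|_Y\Bigr)\le\kappa .
\end{equation}
Then $\|v_a(t)\|_2\to\infty$ as $t\uparrow T$ for some $a\in A$.
\end{proposition}

\begin{proof}
Let $V_a$ correspond to $v_a$ through \eqref{eq:similarity}, and put
$Z_a=V_a-V_*$. Then
\begin{equation}\label{eq:Z}
 \partial_sZ_a+\cL Z_a+\mathcal BZ_a=f_a-Z_a\cdot\nabla Z_a,\qquad
 \mathcal BZ=V_*\cdot\nabla Z+Z\cdot\nabla V_* .
\end{equation}

\smallskip
\noindent\emph{The linearized flow.}
The operator $\mathcal B:X\to Y$ is compact. Indeed, by
\eqref{eq:bilinear} it is a norm limit of operators with coefficients in
$C_c^\infty$, and these are compact by Rellich's theorem. By
\eqref{eq:smoothing}, $\|e^{-s\cL}\|_{Y\to X}\le Cs^{-1/2}$ for
$0<s\le1$. The linear part of \eqref{eq:Z} therefore has a bounded
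solution operator $S(s)$ on $X$, and $S=S(1)$ satisfies
\[
 S-e^{-\cL}=-\int_0^1e^{-(1-s)\cL}\mathcal BS(s)\,ds .
\]
If $Z_j\rightharpoonup0$ in $X$, then $\mathcal BS(s)Z_j\to0$ in $Y$ for
every $s$. Dominated convergence shows that $S-e^{-\cL}$ is compact.
Since $\|e^{-\cL}\|_{X\to X}\le e^{-5/6}$, the spectrum of $S$ in
$\{|\zeta|>e^{-5/6}\}$ consists of isolated eigenvalues of finite
algebraic multiplicity.

Choose $\rho\in(e^{-5/6},1)$ so that the circle $|\zeta|=\rho$ avoids the
spectrum. Let $P_+$ and $P_-$ be the real spectral projections for the
exterior and the interior of this circle. The space $X_+=P_+X$ is
finite-dimensional, and
\[
 \sum_{n\ge0}\rho^{-n}\|S^nP_-\|+\sum_{n\ge0}\rho^n\|S^{-n}P_+\|<\infty .
\]
Consequently there is $M\ge1$ with the following property. If $b>0$ and
$\|R_n\|\le b\rho^n$ for all $n\ge0$, then
\begin{equation}\label{eq:LP}
 a=-\sum_{n\ge0}S^{-n-1}P_+R_n
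\end{equation}
satisfies $\|a\|\le Mb$. Moreover, any sequence with
$\widetilde Z_{n+1}=S\widetilde Z_n+R_n$ and $P_+\widetilde Z_0=a$ obeys
\begin{equation}\label{eq:LPbound}
 \|\widetilde Z_n\|\le M\bigl(\|\widetilde Z_0\|+b\bigr)\rho^n .
\end{equation}
This follows from the formulas
\[
 P_+\widetilde Z_n=-\sum_{j\ge n}S^{n-1-j}P_+R_j,\qquad
 P_-\widetilde Z_n=S^nP_-\widetilde Z_0+\sum_{j<n}S^{n-1-j}P_-R_j .
\]

\smallskip
\noindent\emph{One time step.}
For $s\in[n,n+1]$, estimates \eqref{eq:f}, \eqref{eq:bilinear}, and
\eqref{eq:small} bound the right side of \eqref{eq:Z} in $Y$ by
$C\bigl(\kappa\rho^n(1+\|Z_a\|)+\|Z_a\|^2\bigr)$. Apply Duhamel's
formula, Gronwall's inequality with the integrable kernel $s^{-1/2}$,
and a continuity argument. We obtain $r_0,C_0>0$, depending only on
$\alpha$ and $V_*$, such that $\kappa\le r_0$ and $\|Z_a(n)\|\le r_0$
imply
\begin{equation}\label{eq:step}
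 \begin{aligned}
 \sup_{n\le s\le n+1}\|Z_a(s)\|&\le C_0\bigl(\|Z_a(n)\|+\kappa\rho^n\bigr),\\
 \|Z_a(n+1)-SZ_a(n)\|&\le C_0\bigl(\|Z_a(n)\|^2+\kappa\rho^n\bigr).
 \end{aligned}
\end{equation}

\smallskip
\noindent\emph{The family of data.}
Since $C_c^\infty$ is dense in $X$, there is a linear map
$E:X_+\to C_c^\infty$ with $P_+E=\mathrm{Id}$. Put $M_1=M(2+M\|E\|)$.
Choose $b>0$, and then $\kappa>0$, so that
\begin{equation}\label{eq:constants}
 M_1b\le r_0,\qquad C_0M_1^2b\le\tfrac12,\qquad
 \kappa\le r_0,\qquad C_0\kappa\le\tfrac12b .
\end{equation}
By density and a correction in the range of $E$, there is
$V^0\in C_c^\infty$ with $\|V^0-V_*\|\le b$ and $P_+(V^0-V_*)=0$. Define
\[
 A=\{a\in X_+:\|a\|\le Mb\},\qquad V_a^0=V^0+Ea .
\]
Then $P_+Z_a(0)=a$ and $\|Z_a(0)\|\le(1+M\|E\|)b$ for $a\in A$.

\smallskip
\noindent\emph{The fixed point.}
Let $R_n(a)$ be the image of $Z_a(n+1)-SZ_a(n)$ under the radial
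retraction of $X$ onto the ball of radius $b\rho^n$. By assumption, each
$R_n$ is continuous on $A$. The right side of \eqref{eq:LP}, with
$R_n=R_n(a)$, is then a continuous map from $A$ to $A$. By Brouwer's
theorem, it has a fixed point $a$.

Define $\widetilde Z_0=Z_a(0)$ and
$\widetilde Z_{n+1}=S\widetilde Z_n+R_n(a)$. By \eqref{eq:LPbound},
$\|\widetilde Z_n\|\le M_1b\rho^n$. Suppose that
$Z_a(n)=\widetilde Z_n$. Then \eqref{eq:step} and \eqref{eq:constants}
give
\[
 \|Z_a(n+1)-SZ_a(n)\|\le C_0M_1^2b^2\rho^{2n}+C_0\kappa\rho^n\le b\rho^n .
\]
The retraction thus has no effect at step $n$, and
$Z_a(n+1)=\widetilde Z_{n+1}$. By induction,
$\|Z_a(n)\|\le M_1b\rho^n$ for all $n$. The first estimate in
\eqref{eq:step} now gives $V_a(s)\to V_*$ in $X$. Since $V_*\ne0$,
\[
 \|v_a(t)\|_2=(T-t)^{2\beta-1}\|V_a(s)\|_2\longrightarrow\infty .
 \qedhere
\]
\end{proof}

\subsection{Proof of Theorems~\ref{thm:NS} and~\ref{thm:PE}}

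Take $\kappa$, $A$, and $V_a^0$ from Proposition~\ref{prop:persistence}.
Fix $0<T\le\min(1,T_0)$ such that $T^{5/6}(|\Omega|+\nu_1)\le\kappa/2$.
Let $v_a^0$ be the right side of \eqref{eq:data2D}. These fields belong
to $C_c^\infty(\R^2;\R^2)$ and are bounded in every Sobolev space,
uniformly for $a\in A$.

The derivative of the Dirac mass does not belong to $H^{-3/2}(\R)$.
Hence there are functions $\chi\in C_c^\infty((-1,1))$ with $\chi'(0)=1$
and arbitrarily small $H^{3/2}$ norm. By taking the odd part, we may
assume that $\chi$ is odd. Define
\[
 u_a^0(x)=\bigl(\chi'(x_3)\,v_a^0(x_h),\ -\chi(x_3)\dv v_a^0(x_h)\bigr),
\]
extended periodically in $x_3$ in the case of \eqref{eq:PE}. These data
are smooth, compactly supported, divergence-free, and symmetric. Their
horizontal parts have zero vertical mean and have trace $v_a^0$ on
$x_3=0$. Moreover,
\[
 \|u_a^0\|_{H^{1/2}}\le C\|v_a^0\|_{H^2}\|\chi\|_{H^{3/2}} .
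\]
Choose $\chi$ so that, for all $a\in A$, this norm is less than
$\varepsilon$ and the right side of \eqref{eq:pressure} is at most
$\kappa/2$.

Suppose that the classical solution $u_a$ with datum $u_a^0$ has
lifespan greater than $T$ for every $a\in A$. By Lemma~\ref{lem:trace},
its trace $v_a$ solves \eqref{eq:burgers}, and \eqref{eq:small} holds.
By Lemma~\ref{lem:local} and the trace theorem, $v_a(t)\in X$ depends
continuously on $a$. Proposition~\ref{prop:persistence} gives $a\in A$
such that $\|v_a(t)\|_2\to\infty$ as $t\uparrow T$. This is impossible,
because the horizontal part of $u_a$ is bounded in $H^1$ on $[0,T]$.

Therefore $T_*\le T\le T_0$ for some $a\in A$. For this solution,
Lemma~\ref{lem:local} gives $\int_0^{T_*}\|\su\|_\infty^2\,dt=\infty$.
Both theorems follow. \qed

\end{document}
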